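\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sM}{\mathsf M}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\kn}[1]{\|#1\|_{KN}}

\begin{document}

\title[B\'erard's gain at the critical exponent]
{Critical eigenfunction estimates with B\'erard's gain on manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every compact manifold without conjugate points, and so on every compact manifold of nonpositive curvature, the universal $L^{p_c}$ bound for eigenfunctions, $p_c=\frac{2(n+1)}{n-1}$, improves by a factor of $(\log\la)^{-1/2}$. This is the gain that B\'erard found for the sup-norm, and our estimate implies his. The best previous gain in this generality was $(\log\la)^{-1/p_c}$, which cannot be improved with spectral windows of width $(\log\la)^{-1}$. We prove the optimal critical estimate for all windows of width at least $(\log\la)^{-p_c/2}$. The proof uses a Kakeya-Nikodym inequality of Blair and Sogge to reduce to a few thin tubes, and then follows each tube for a time determined by its own recurrence and rate of expansion.
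\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold without boundary, of dimension $n\ge2$, and put $P=\sqrt{-\Delta_g}$. We write $\chi_I$ for the spectral projection of $P$ onto an interval $I$, and $e_\la$ for any solution of
$$Pe_\la=\la e_\la,\qquad \|e_\la\|_{L^2(M)}=1.$$
The universal estimates of Sogge~\cite{Sef} say that for $\la\ge1$ and $2\le p\le\infty$
\begin{equation}\label{sogge}
\|\chi_{[\la,\la+1]}\|_{L^2\to L^p}\le C\la^{\mu(p)},\qquad
\mu(p)=\max\bigl(\tfrac{n-1}2(\tfrac12-\tfrac1p),\ \tfrac{n-1}2-\tfrac np\bigr).
\end{equation}
They all follow from the one at the critical exponent $p_c=\frac{2(n+1)}{n-1}$, where $\mu(p_c)=1/p_c$. This exponent is sensitive to concentration both at points and along geodesics.

If the sectional curvatures are nonpositive, the work of B\'erard~\cite{Berard} gives
\begin{equation}\label{berard}
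\|e_\la\|_{L^\infty(M)}\le C\la^{\frac{n-1}2}(\log\la)^{-\frac12}.
\end{equation}
Hassell and Tacy~\cite{HT} obtained the same gain for each $p>p_c$, with a constant depending on $p$. By a result of Bonthonneau~\cite{Bon}, it is enough for both estimates that $(M,g)$ have no conjugate points.

The first improvement at $p_c$ valid for all eigenfunctions is due to Sogge~\cite{Sloglog}, who gained $(\log\log\la)^{-2/(n+1)^2}$ under the assumption of nonpositive curvature. Blair and Sogge~\cite{BSlog} replaced this by a power of $\log\la$, the power was improved by Blair, Huang and Sogge~\cite{BHS}, and Huang and Sogge~\cite{HS} proved that
\begin{equation}\label{HS}
\|\chi_{[\la,\la+(\log\la)^{-1}]}\|_{L^2\to L^{p_c}}\le C\la^{\frac1{p_c}}(\log\la)^{-\frac1{p_c}}.
\end{equation}
They also showed that the gain is $(\log\la)^{-1/2}$ when the curvature is strictly negative. Recently Zhang~\cite{Zhang} extended \eqref{HS} to manifolds without conjugate points, and the stronger bound to manifolds with Anosov geodesic flow.

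Inequality \eqref{HS} is sharp on flat manifolds. To do better for eigenfunctions one therefore has to use narrower windows, and hence times longer than $\log\la$. This has been done when the whole flow expands slowly, as on tori (see \cite{BHS}, \cite{Pezzi}, and, for $p<p_c$, Blair~\cite{Blair}). A general manifold of nonpositive curvature, however, has both flat and exponentially unstable geodesics, and as far as we know \eqref{HS} has remained the best bound for its eigenfunctions. Our main result is that B\'erard's gain holds at the critical exponent with no further hypothesis.

\begin{theorem}\label{thm1}
Suppose that $(M,g)$ has no conjugate points. Then there is a constant $C=C(M,g)$ such that for $\la\ge3$
\begin{equation}\label{main}
\|e_\la\|_{L^{\frac{2(n+1)}{n-1}}(M)}\le C\la^{\frac{n-1}{2(n+1)}}(\log\la)^{-\frac12}.
\end{equation}
More generally,
\begin{equation}\label{main2}
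\|\chi_{[\la,\la+\delta]}\|_{L^2\to L^{p_c}}\le C(\la\delta)^{\frac1{p_c}}
\qquad\text{if }\ (\log\la)^{-\frac{n+1}{n-1}}\le\delta\le1.
\end{equation}
\end{theorem}

The smallest allowed $\delta$ in \eqref{main2} gives \eqref{main}, and $\delta=(\log\la)^{-1}$ gives \eqref{HS}. On surfaces, for example, the gain in $L^6$ goes from $(\log\la)^{-1/6}$ to $(\log\la)^{-1/2}$.

Interpolation with $L^2$ shows that the norm from $L^2$ to $L^p$ is $O((\la\delta)^{\mu(p)})$ for $2\le p\le p_c$ and the same range of $\delta$. In particular
\begin{equation}\label{sub}
\|e_\la\|_{L^p(M)}\le C\la^{\mu(p)}(\log\la)^{-\frac{n+1}2(\frac12-\frac1p)},\qquad 2\le p\le p_c,
\end{equation}
whereas \cite{HS} and \cite{Zhang} have $n-1$ in place of $n+1$. The window estimates are optimal for each such $p$ and $\delta$, as one sees on $\R^n/(2\pi\Z)^n$ by testing them on $e^{i\la x_1}\sum_{|k|^2\le\la\delta}e^{ik\cdot x'}$, $\la\in\mathbb N$.

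For $p\ge p_c$, Bernstein's inequality turns \eqref{main} into the bounds of B\'erard and of Hassell and Tacy, with a constant independent of $p$. Thus any improvement of \eqref{main} would improve \eqref{berard}. The same goes for an extension of \eqref{main2} to essentially smaller $\delta$.

Our argument also enlarges the class of manifolds for which windows of width $(\log\la)^{-1}$ already suffice. Let $\Phi_t$ be the geodesic flow on the unit tangent bundle $SM$.

\begin{theorem}\label{thm2}
Suppose that $(M,g)$ has no conjugate points and that for some $c>0$
\begin{equation}\label{growth}
\|d\Phi_t(\omega)\|\ge ce^{ct}\qquad\text{for all }\omega\in SM,\ t\ge0.
\end{equation}
Then $\|\chi_{[\la,\la+\delta]}\|_{L^2\to L^{p_c}}\le C\la^{1/p_c}\delta^{1/2}$ for $\la\ge3$ and $(\log\la)^{-1}\le\delta\le1$.
\end{theorem}

Condition \eqref{growth} asks for just one expanding direction. Besides Anosov flows, it covers all manifolds of nonpositive sectional curvature and negative Ricci curvature (see \S\ref{secfinal}), such as compact locally symmetric spaces of noncompact type and of any rank. Hypotheses of this kind were used for $p<p_c$ in \cite{Blair}.

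We prove the two theorems together. We set $\beta=\delta^{2/p_c}$ in the case of Theorem~\ref{thm1} and $\beta=\delta$ in the case of Theorem~\ref{thm2}, so that in both cases
\begin{equation}\label{beta}
\delta\ge(\log\la)^{-3},\qquad \beta\ge\delta,\qquad\beta\ge(\log\la)^{-1}.
\end{equation}
We must show that $\int|u|^{p_c}\,dV_g\le C\la\beta^{p_c/2}$ for large $\la$ whenever
\begin{equation}\label{u}
u=\chi_{[\la,\la+\delta]}u,\qquad\|u\|_{L^2(M)}=1.
\end{equation}
For $\xi\in SM$ let $\gamma_\xi$ be the geodesic with $\dot\gamma_\xi(0)=\xi$, and let $\T(\xi,a,r)$ be the closed $r$-neighborhood of $\gamma_\xi([-a,a])$. Most of the work goes into the following bound for a small number of thin tubes.

\begin{proposition}\label{proptubes}
Assume the hypotheses of one of the two theorems, and fix a sufficiently small $\e>0$. Let $\la$ be large, let $u$ satisfy \eqref{u}, and put $\La=\la^\e$. If $E$ is a measurable set which is covered by at most $\La$ tubes $\T(\xi_j,3,\La\la^{-1/2})$, and on which $|u|\le\La\la^{\frac{n-1}4}$, then
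$$\int_E|u|^{p_c}\,dV_g\le C\la\beta^{p_c/2}.$$
\end{proposition}

Here is an informal account of why this should be true. Near a geodesic, $u$ nearly solves a Schr\"odinger equation in which arclength plays the role of time. Without conjugate points this equation has a global Strichartz estimate, so the $L^{p_c}$ norm along a long stretch of the geodesic is controlled by the $L^2$ flux through one cross-section. If the geodesic does not come back close to itself within time $c\log\la$, the flux is $O(1/\log\la)$, which is what we want. If it does come back, the linearized flow along it is nearly periodic and has a Lyapunov exponent $\varkappa$. A beam can then be followed for a time of order $\varkappa^{-1}\log\la$, while it interacts with itself only for a time of order $\varkappa^{-1}$. The ratio of these times is $\log\la$ however small $\varkappa$ may be. If $\varkappa$ is extremely small, we stop at time $1/\delta$.

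There are two obstacles to making this rigorous. The period of an almost closed geodesic depends on the scale at which it is observed; this is dealt with in Lemma~\ref{lemgap}. Also, the estimates for different orbits must be added up without loss, although neighborhoods of long orbit segments have no doubling property; this is done by a covering argument in \S\ref{secproof}.

Several ingredients come from earlier work. The treatment of large values of $u$ is that of \cite{Sloglog}, \cite{BSlog}, \cite{BHS} and \cite{HS}, and goes back to Bourgain~\cite{Bourgain}. The control of the Jacobi determinant by fractional integration in time, in the absence of conjugate points, appears in Zhang~\cite{Zhang}, and Lemma~\ref{lemstr} contains a version of it. The Schr\"odinger approximation is the classical one used for Gaussian beams (see \cite{Ralston}). Propagation times depending on the trajectory were used by Rivi\`ere~\cite{Riviere}, and the separation of looping from non-looping tubes by Canzani and Galkowski~\cite{CG}. The logarithmic behavior near a single unstable closed geodesic was found by Colin de Verdi\`ere and Parisse~\cite{CP}.

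In \S\ref{seclocal} we carry out the reduction to a few tubes, which works on any manifold. In \S\ref{secmodel} we study the model equation along a geodesic, and in \S\ref{secorbit} we use it to estimate $u$ near one orbit. Proposition~\ref{proptubes} and the theorems are proved in \S\ref{secproof}, and \S\ref{secfinal} describes what remains open. We write $A\lesssim B$ for $A\le CB$. Such constants may depend on $(M,g)$ and $\e$, but constants that occur as exponents never depend on $\e$. We always take $\la$ large once $\e$ has been fixed.

\section{The local arguments}\label{seclocal}

From now on
$$d=n-1,\qquad q=p_c=\tfrac{2(d+2)}d\in(2,6],\qquad H=\frac{\Delta_g+\la^2}{2\la}.$$
Note that $d(q-2)/4=1$ and $\frac12-\frac1q=\frac1{d+2}$. We give $SM$ the Sasaki metric and write $\dist$ for distances in both $M$ and $SM$. The first two derivatives of $\Phi_t$ are $O(e^{C|t|})$, and $\Phi_t(-\omega)=-\Phi_{-t}\omega$.

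If $\gamma:\R\to M$ is a unit speed geodesic and $\{E_i\}$ is a parallel orthonormal frame of its normal bundle, Fermi coordinates are given by
$$\kappa_\gamma(s,y)=\exp_{\gamma(s)}\sum y_iE_i(s),\qquad (s,y)\in\R\times\R^d.$$
The theorems are not affected if $g$ is multiplied by a constant. So we may assume that the injectivity radius exceeds $100$, and that $\kappa_\gamma$ embeds each set $\{|s-s_0|\le20,\ |y|\le20\}$ and distorts lengths there by a factor of at most two. We write $\mathcal J\,dsdy$ for the pullback of $dV_g$. The usual expansion of the metric gives, uniformly in $\gamma$,
\begin{equation}\label{fermi}
\Delta_g=\partial_s^2+\Delta_y+\langle\mathcal R(s)y,y\rangle\partial_s^2
+O(|y|^3)\partial_s^2+O(|y|^2)\partial_y\partial_{s,y}+O(|y|)\partial_{s,y},
\end{equation}
where $\mathcal R(s)$ is the symmetric matrix for which the Jacobi equation reads $\ddot y+\mathcal Ry=0$.

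We shall quote three local results. The first is the ball estimate \cite[Lemma 2.2]{Sloglog}:
\begin{equation}\label{ball}
\|\chi_{[\la,\la+1]}v\|_{L^2(B(x,r))}\lesssim r^{\frac12}\|v\|_2,\qquad r\ge\la^{-1}.
\end{equation}

For the second, fix $\rho\in\mathcal S(\R)$ with $\rho(0)=1$ such that $\hat\rho\ge0$ is supported in $(t_0/2,t_0)$, with $t_0>0$ small. Then $|\rho|\ge\frac12$ on $[-1,1]$. By \cite[Lemma 5.1.3]{SFIO}, the operator $\sigma_\la=\rho(\la-P)$ and its adjoint have kernels of the form
\begin{equation}\label{kernel}
\la^{\frac d2}a_\la(x,x')e^{\pm i\la\dist(x,x')}+O(\la^{-\infty}),
\end{equation}
where $a_\la$ is bounded in $C^\infty$ and supported where $0<c\le\dist(x,x')\le\frac12$.

The third is the theorem of Blair and Sogge \cite[Theorem 1.1]{BSKN}. Fix $p$ with $\frac{2(n+2)}n<p<q$, and let
$$\kn v=\sup_{\xi\in SM}\|v\|_{L^2(\T(\xi,1,\la^{-1/2}))}.$$
The theorem says that if $\|v\|_2\approx1$ and $\|H^kv\|_2\lesssim1$ for $1\le k\le n$, then $\|v\|_p^p\lesssim\la^{d(p-2)/4}\kn v^{q-p}$. We use it in the form
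\begin{equation}\label{KN}
\|v\|_p^p\lesssim\la^{\frac{d(p-2)}4}\bigl(\kn v+\la^{-\frac d4}\bigr)^{q-p}
\quad\text{if }\ \|H^kv\|_2\lesssim1,\ \ 0\le k\le n.
\end{equation}
To get \eqref{KN}, apply the theorem to $w$ and $v+w$, where $w=a(x)e^{i\la\dist(x,x_0)}$ and $a$ is a bump function supported in $\{1<\dist(x,x_0)<2\}$ with $\|a\|_2=\|v\|_2+1$.

A consequence of \eqref{ball} is that transverse tubes share little mass.

\begin{lemma}\label{lemoverlap}
Let $0<\vartheta\le1$ and $\la^{-1}\le r\le1$. Let $\gamma_1,\gamma_2$ be geodesic segments of length at most one with $\dist(\dot\gamma_1(s),\pm\dot\gamma_2(s'))\ge\vartheta$ for all $s,s'$ and both signs. If $v=\chi_{[\la,\la+1]}v$, then the integral of $|v|^2$ over the intersection of their $r$-neighborhoods is $O(r\vartheta^{-1}\|v\|_2^2)$.
\end{lemma}

\begin{proof}
Suppose that $x,x'$ lie in the intersection and $\dist(x,x')\ge10r$. Each $\gamma_i$ passes within $r$ of both points. Hence it has a tangent vector which is, up to sign, within $Cr/\dist(x,x')$ of the initial vector of the segment from $x$ to $x'$. So $\dist(x,x')\lesssim r/\vartheta$, and we can use \eqref{ball}.
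\end{proof}

Next we show that, on a thin tube, a quasimode consists essentially of two waves moving along the axis. Fix $\varphi\in C_0^\infty(\R^n)$, supported in the unit ball and with integral one, and let $\varphi_h=h^{-n}\varphi(\cdot/h)$. In Fermi coordinates about $\gamma_\xi$ put $Q^\pm v=(e^{\pm i\la s}\varphi_h)*v$.

\begin{lemma}\label{lemwaves}
Let $1\le K\le R\le\la^{1/12}$ and $h=\la^{-1/2}R^{-4}$. Then
$$\|v-Q^+v-Q^-v\|_{L^2(\T(\xi,3,K\la^{-1/2}))}\lesssim(K/R)^{\frac12}\bigl(\|v\|_2+\|Hv\|_2\bigr).$$
\end{lemma}

\begin{proof}
Assume that $\|v\|_2+\|Hv\|_2=1$, so that $\|\nabla^kv\|_2\lesssim\la^k$ for $k\le2$. We may replace $v$ by $w=\psi(s,\la^{1/2}y/R)v$, where $\psi$ is a fixed cutoff equal to one on $[-5,5]\times B(0,2)$. By \eqref{fermi} and Leibniz's rule,
$$(\partial_s^2+\Delta_y+\la^2)w=w_0+\operatorname{div}_yw_1,\qquad
\|w_0\|_2\lesssim\la R^2,\quad\|w_1\|_2\lesssim\la^{\frac12}R^{-1}.$$
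Write the variable dual to $(s,y)$ as $\eta=(\eta_1,\la^{1/2}\zeta)$ and put $a=(\la^2-\eta_1^2)/\la$. Taking Fourier transforms, we get
$$\|\Omega\hat w\|_2\lesssim1,\qquad\text{where }\ \Omega=1+\frac{|a-|\zeta|^2|}{R^2+|\zeta|/R}.$$
The operator $I-Q^+-Q^-$ has the bounded symbol
$$m(\eta)=1-\hat\varphi(h(\eta-\la e_1))-\hat\varphi(h(\eta+\la e_1)).$$

Consider first the region $|\zeta|\le R^3$. If $|a-|\zeta|^2|\ge R^3$, then $\Omega\gtrsim R$. If not, then $||\eta_1|-\la|\le2R^6$, so $\eta$ is within $CR^3\la^{1/2}$ of $\la e_1$ or $-\la e_1$, and $|m|\lesssim hR^3\la^{1/2}+(h\la)^{-1}\lesssim R^{-1}$. By Plancherel's theorem this region contributes $O(R^{-1})$.

For $|\zeta|>R^3$ we use the trace inequality \cite[Theorem 7.1.26]{Hor}
$$\Bigl\|\int_{|\zeta|=\varrho}e^{iz\cdot\zeta}G\,dS\Bigr\|_{L^2(|z|\le K)}\lesssim K^{\frac12}\|G\|_{L^2(dS)}.$$
It is uniform in $\varrho$ by scaling, and trivial if $d=1$. For fixed $\eta_1$ and $\varrho=|\zeta|>R^3$ we have $\Omega\gtrsim1+R|\varrho-\sqrt{a_+}|$, so $\int_{R^3}^\infty\Omega^{-2}d\varrho\lesssim R^{-1}$. Polar coordinates, the Cauchy-Schwarz inequality in $\varrho$ and Plancherel's theorem in $s$ now show that this region contributes $O((K/R)^{1/2})$.
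\end{proof}

We shall use the dual statement. If $G\in L^2$ is supported in $\T(\xi,3,K\la^{-1/2})$ and $F^\pm=(Q^\pm)^*G$, the adjoint being taken with respect to $dV_g$, then
\begin{equation}\label{dual}
|\langle v,G-F^+-F^-\rangle|\lesssim(K/R)^{\frac12}\|G\|_2\bigl(\|v\|_2+\|Hv\|_2\bigr).
\end{equation}
Moreover, for every $k$,
\begin{equation}\label{packet}
|\nabla^k(e^{\mp i\la s}F^\pm)|\lesssim_kh^{-k}\mathcal A_h|G|,\qquad
\mathcal A_hG(x)=h^{-n}\int_{B(x,2h)}G\,dV_g.
\end{equation}
The operators $\mathcal A_h$ are uniformly bounded on all Lebesgue spaces.

\begin{lemma}\label{lemloc}
Fix $c>0$. If $1\le K\le R$, $\la^c\le R\le\la^{1/12}$, $a\in\{1,2\}$, and $G$ is supported in $\T(\xi,a,K\la^{-1/2})$, then
$$\|\sigma_\la G\|_{L^2(M\setminus\T(\xi,a+1,R^5\la^{-1/2}))}\lesssim(K/R)^{\frac12}\|G\|_2.$$
The same is true of $\sigma_\la^*$.
\end{lemma}

\begin{proof}
Since $\sigma_\la^*$ and $H\sigma_\la^*$ are bounded on $L^2$, \eqref{dual} shows that $\sigma_\la(G-F^+-F^-)$ obeys this bound on all of $M$. Put $\vartheta=R^5\la^{-1/2}$ and let $x\notin\T(\xi,a+1,\vartheta)$. By \eqref{kernel}, $\sigma_\la F^\pm(x)$ is an oscillatory integral with phase $\la(\pm\dist(x,x')\pm s(x'))$. On the support of the integrand, the geodesic from $x'$ to $x$ starts at a distance $\gtrsim\vartheta$ from the tangent vectors $\pm\dot\gamma_\xi$, for otherwise $x$ would be in the larger tube. So the gradient of the phase in $x'$ has size $\gtrsim\la\vartheta$. By \eqref{packet}, each integration by parts gains $(\la\vartheta)^{-1}(h^{-1}+\vartheta^{-1})\lesssim R^{-1}$. Thus $\sigma_\la F^\pm(x)=O(\la^{-\infty}\|G\|_2)$. The proof for $\sigma_\la^*$ is identical.
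\end{proof}

We can now dispose of the small values of $u$ outside a few tubes.

\begin{proposition}\label{propreduce}
Let $\e>0$ be small, $\La=\la^\e$ and $\alpha=\La^{1/80}$. Suppose that $u=\chi_{[\la,\la+1]}u$ and $\|u\|_2=1$, and put $A_-=\{|u|\le\la^{d/4}\alpha^{1/3}\}$. Then there is a union $E_0$ of at most $\La$ tubes $\T(\xi_j,3,\La\la^{-1/2})$ such that, for some $c>0$ depending on $\e$,
$$\int_{A_-\setminus E_0}|u|^q\,dV_g\lesssim\la^{1-c}.$$
\end{proposition}

\begin{proof}
Write $u=\sigma_\la f$ with $\|f\|_2\le2$. Choose tubes $\T_j=\T(\xi_j,2,\alpha^{10}\la^{-1/2})$ one at a time, for as long as possible, subject to
$$\int_{\T_j\setminus\bigcup_{i<j}\T_i}|f|^2\,dV_g\ge\alpha^{-2}.$$
At most $4\alpha^2$ tubes are chosen. Let $f_2$ be the restriction of $f$ to their union, $f_1=f-f_2$, and $u_i=\sigma_\la f_i$.

The $L^2$ norm of $f_1$ on any tube of this size is at most $\alpha^{-1}$. So Lemma~\ref{lemloc} for $\sigma_\la^*$, with $K=1$ and $R=\alpha^2$, gives $\kn{u_1}\lesssim\alpha^{-1}$ by duality. Hence $\|u_1\|_p^p\lesssim\la^{d(p-2)/4}\alpha^{-(q-p)}$ by \eqref{KN}. Next, let $E_0=\bigcup\T(\xi_j,3,\alpha^{80}\la^{-1/2})$. Lemma~\ref{lemloc} with $K=\alpha^{10}$ and $R=\alpha^{16}$ gives $\|u_2\|_{L^2(M\setminus E_0)}\lesssim\alpha^2\alpha^{-3}$. Since $|u|\le2\max|u_i|$,
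\begin{align*}
\int_{A_-\setminus E_0}|u|^q\,dV_g
&\lesssim(\la^{\frac d4}\alpha^{\frac13})^{q-p}\|u_1\|_p^p+(\la^{\frac d4}\alpha^{\frac13})^{q-2}\|u_2\|^2_{L^2(M\setminus E_0)}\\
&\lesssim\la\bigl(\alpha^{-\frac23(q-p)}+\alpha^{-\frac23}\bigr).\qedhere
\end{align*}
\end{proof}

\section{The model equation along a geodesic}\label{secmodel}

For the rest of the paper $(M,g)$ has no conjugate points. Fix a geodesic $\gamma$. Let $\sA(s,s')$ and $\sB(s,s')$ be the matrix solutions in $s$ of the Jacobi equation with $(\sA,\dot\sA)=(0,I)$ and $(\sB,\dot\sB)=(I,0)$ at $s=s'$. Then $\sA$ is invertible for $s\ne s'$. The fundamental matrix
$$S(s,s')=\begin{pmatrix}\sB&\sA\\ \dot\sB&\dot\sA\end{pmatrix}$$
is symplectic, and $\|S(s,s')\|=\|S(s',s)\|=\|d\Phi_{s-s'}(\dot\gamma(s'))\|\ge1$. The model operator is
$$\mathcal L=i\partial_s+\tfrac12\Delta_z-\tfrac12\langle\mathcal R(s)z,z\rangle,\qquad z\in\R^d.$$
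Its propagator $\U(s,s')$ is a metaplectic operator associated with $S(s,s')$ (see \cite[Chapter 4]{Folland}). So it is unitary on $L^2(\R^d)$, it preserves $\mathcal S(\R^d)$, and for $s\ne s'$ its kernel has modulus $(2\pi)^{-d/2}|\det\sA(s,s')|^{-1/2}$. Also, if $\mathcal Z$ is the column of operators $(z,-i\nabla_z)$, then
\begin{equation}\label{heis}
\mathcal Z\,\U(s,s')=\U(s,s')\,S(s,s')\mathcal Z.
\end{equation}

\begin{lemma}\label{lemstr}
Uniformly in $\gamma$, we have
\begin{equation}\label{disp}
\|\U(s,s')\|_{L^{q'}\to L^q}\lesssim\|S(s,s')\|^{-\frac1{d+2}}\qquad\text{if }\ |s-s'|\ge1,
\end{equation}
and, for all $s$ and all bounded intervals $I$,
\begin{equation}\label{str}
\Bigl\|\int_I\U(s,s')f(s')\,ds'\Bigr\|_{L^2(\R^d)}\lesssim\|f\|_{L^{q'}(I\times\R^d)}.
\end{equation}
\end{lemma}

\begin{proof}
By interpolation, $\|\U(s,s')\|_{q'\to q}\le|\det\sA(s,s')|^{-1/(d+2)}$.

To prove \eqref{disp}, suppose that $s>s'$; the other case follows by taking adjoints. Choose $k>0$ with $\mathcal R\ge-k^2$. Let $\sY$ be a matrix solution of the Jacobi equation such that $\sY(s_*)=0$ and $\dot\sY(s_*)$ is invertible. Then $\dot\sY\sY^{-1}$ is a symmetric solution of the Riccati equation on each side of $s_*$, and comparison gives the standard bound (see \cite{Eberlein})
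$$\|\dot\sY\sY^{-1}(t)\|\le k\coth(k|t-s_*|).$$
We apply this to $\sA$ at $t=s$, and to $\sY(t)=\sB(t)-\sA(t)\sA(s)^{-1}\sB(s)$ at $t=s'$. It follows that $\dot\sA\sA^{-1}$ and $\sA^{-1}\sB$ are bounded for $s-s'\ge\frac12$. The Wronskian identity gives
$$\dot\sB=\dot\sA\sA^{-1}\sB-\sA^{-T},\qquad\partial_s(\sA^{-1}\sB)=-\sA^{-1}\sA^{-T},$$
where $\sA^{-T}$ is the transpose of $\sA^{-1}$. Hence $\int_{s-1/2}^s\|\sA^{-1}\|^2\lesssim1$ for $s-s'\ge1$. As $\dot\sA\sA^{-1}$ is bounded, we deduce that $\|\sA^{-1}\|\lesssim1$ there (compare \cite{Bon}). Therefore $\|S\|\lesssim\|\sA\|\lesssim|\det\sA|$, which gives \eqref{disp}.

For \eqref{str}, take $s_*<\inf I$ and $\sY(t)=\sA(t,s_*)$. Reduction of order gives, for $s,s'\in I$,
$$\sA(s,s')=\sY(s)\Bigl(\int_{s'}^s\sY^{-1}\sY^{-T}dt\Bigr)\sY(s')^T.$$
Let $w=|\det\sY|^{-2/d}$ and let $\phi$ be a primitive of $w$. Since $\det^{1/d}$ is concave and homogeneous on positive matrices,
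$$|\det\sA(s,s')|^{-\frac1{d+2}}\le\frac{w(s)^{1/q}w(s')^{1/q}}{|\phi(s)-\phi(s')|^{2/q}}.$$
Put $a(s)=\|f(s)\|_{q'}$. The square of the left side of \eqref{str} is at most the integral of $a(s)a(s')$ against this kernel. Change variables to $\phi$ and use the Hardy-Littlewood-Sobolev inequality. We obtain the bound $C\|aw^{-1/q'}\|_{L^{q'}(d\phi)}^2=C\|a\|_{L^{q'}(ds)}^2$.
\end{proof}

To transfer these bounds to $M$, we associate with a function $v$ on $M$ the function
$$v_\gamma(s,z)=\la^{-\frac d4}e^{-i\la s}\,v\bigl(\kappa_\gamma(s,\la^{-\frac12}z)\bigr).$$
On a single Fermi chart, $\|v_\gamma\|_2\approx\|v\|_2$ and $\|v_\gamma\|_{q'}\approx\la^{1/q}\|v\|_{q'}$. The next lemma makes precise the idea that $u$ is controlled by its flux. The geodesic is allowed to come back to itself any number of times.

\begin{lemma}\label{lemflux}
There is a $c_1=c_1(n)>0$ for which the following holds. Let $I=[s_0,s_1]$, $\ell\ge1$ and $I^*=[s_0,s_1+\ell]$. Suppose that $K\ge1$, $X\ge2+|I^*|$, $K'=KX^4\le\la^{c_1}$, and $\|S(s,s')\|\le X$ on $I^*\times I^*$. Let $f_*$ be supported in $I\times\{|z|\le K\}$, with $0\le f_*\le K$ and $\|f_*\|_{q'}\le X$, and let $f\in C_0^\infty(\R^n)$ satisfy
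\begin{equation}\label{fbounds}
|\partial_s^a\nabla_z^{a'}f|\lesssim\la^{\frac a2}K^{a+a'}f_*,\qquad a\le1,\ a'\le4.
\end{equation}
Put $V(s)=-i\int_{s_0}^s\U(s,s')f(s')\,ds'$. Then, if $u\in C^\infty(M)$ and $\|u\|_2\le1$,
\begin{multline*}
\Bigl|\iint u_\gamma\bar f\mathcal J\,dsdz\Bigr|\lesssim X^{-1}+\sup_s\|V(s)\|_2
\Bigl(\ell^{-\frac12}\|u_\gamma\|_{L^2([s_1,s_1+\ell]\times\{|z|\le K'\})}\\
+\int_{I^*}\|(Hu)_\gamma(s)\|_{L^2(|z|\le K')}\,ds\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
We have $\mathcal LV=f$. By \eqref{heis}, \eqref{str} and \eqref{fbounds},
\begin{equation}\label{Vder}
\|\nabla_z^kV(s)\|_2\lesssim(KX)^kX,\qquad s\in I^*,\ k\le4.
\end{equation}
Let $\psi(s)$ equal one for $s\le s_1$ and zero for $s\ge s_1+\ell$, with $|\psi^{(k)}|\lesssim\ell^{-k}$. Let $\chi\in C_0^\infty(B(0,1))$ equal one on $B(0,\frac12)$, and put $W=\psi(s)\chi(z/K')V$. Then $W$ has compact support, and
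$$\mathcal LW=f+i\psi'\chi(z/K')V+\mathcal E_1,\qquad\mathcal E_1=\tfrac12\psi\,[\Delta_z,\chi(z/K')]V.$$
By \eqref{Vder}, $\|\mathcal E_1(s)\|_2\lesssim KX^2/K'=X^{-2}$.

Now apply $H$, for the pulled back metric on $\R\times\{|y|<1\}$, to the function $\la^{d/4}e^{i\la s}W(s,\la^{1/2}y)$. By \eqref{fermi} the result is $\la^{d/4}e^{i\la s}(\mathcal LW+\mathcal E_2)(s,\la^{1/2}y)$, where
$$|\mathcal E_2|\lesssim\la^{-\frac12}(1+|z|)^3\Bigl(\sum_{k\le2}|\nabla_z^kW|+\sum_{k\le1}|\partial_s\nabla_z^kW|\Bigr)+\la^{-1}|\partial_s^2W|.$$
We express the $s$-derivatives of $V$ by means of $\mathcal LV=f$, and use \eqref{fbounds} and \eqref{Vder}. The only positive power of $\la$ that appears is the $\la^{1/2}$ coming from $\partial_sf$, and it occurs only in $\partial_s^2W$. Thus $\|\mathcal E_2(s)\|_2\lesssim\la^{-1/2}(K')^C\le X^{-2}$ if $c_1$ is small.

Since $\kappa_\gamma$ is a local isometry for the pulled back metric, Green's formula gives
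$$\iint u_\gamma\,\overline{(\mathcal LW+\mathcal E_2)}\,\mathcal J\,dsdz=\iint(Hu)_\gamma\overline W\mathcal J\,dsdz.$$
The $L^2$ norm of $u_\gamma$ over the part of the support of $W$ above any unit interval is $O(1)$. So $\mathcal E_1$ and $\mathcal E_2$ contribute $O(|I^*|X^{-2})=O(X^{-1})$. The remaining terms are estimated by the Cauchy-Schwarz inequality.
\end{proof}

\section{Estimates near a single orbit}\label{secorbit}

We begin by showing that an orbit segment has a well defined period at some scale not much larger than a prescribed one. It is essential that only boundedly many scales have to be tried.

\begin{lemma}\label{lemgap}
There is a constant $C=C(M,g)$ with the following property. Let $\omega\in SM$, $\tau\ge1$, $Y\ge Ce^{C\tau}$ and $0<r\le Y^{-C}$. Then there are $\theta\in[r,rY^{4n}]$ and $\ell\in[1,\tau]$ such that
\begin{equation}\label{gap}
\dist(\Phi_t\omega,\omega)>Y\theta\qquad\text{for }\ 1\le t<\ell/2,
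\end{equation}
and either $\ell=\tau$ or $\dist(\Phi_\ell\omega,\omega)\le\theta$.
\end{lemma}

\begin{proof}
Put $\varrho(t)=\dist(\Phi_t\omega,\omega)$ and $\theta_i=rY^i$. Note that $\varrho(t)\ge t$ for $0\le t\le2$. Let $\ell_i$ be the least $t\in[1,\tau]$ with $\varrho(t)\le\theta_i$, and $\ell_i=\tau$ if there is none. If $\ell_{i+1}\ge\ell_i/2$ for some $0\le i\le4n$, we can take $\theta=\theta_i$ and $\ell=\ell_i$. Suppose instead that $\ell_{i+1}<\ell_i/2$ for all these $i$. Then $\varrho(\ell_j)\le\theta_j$ and $\ell_j>2$ for $1\le j\le4n+1$. We shall get a contradiction by producing too many independent Jacobi fields. In this proof $A\preceq B$ means $A\le C'e^{C'\tau}B$ with $C'=C'(M,g)$.

Embed $SM$ in a Euclidean space. Let $c(s)$ be the $\ell_1$-periodic function which equals $\Phi_s\omega$ on $[0,\ell_1)$, and consider
$$e_t=c(\cdot+t)-c\in L^2(\R/\ell_1\Z).$$
The function $t\mapsto\|e_t\|$ is even, $\ell_1$-periodic and subadditive. For $s,t\in[0,\ell_1)$, the difference between $e_t(s)$ and $\Phi_s(\Phi_t\omega)-\Phi_s\omega$ is $\preceq\theta_1$. Therefore, for $0\le t<\ell_1$,
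\begin{equation}\label{et}
\|e_t\|\preceq\varrho(t)+\theta_1,\qquad\varrho(t)\preceq\|e_t\|+\theta_1,\qquad
\dist(e_t,\mathcal V)\preceq\varrho(t)^2+\theta_1,
\end{equation}
where $\mathcal V$ is the $(2n-1)$-dimensional space of functions $s\mapsto d\Phi_s(\omega)v$, $0\le s<\ell_1$, with $v\in T_\omega SM$.

Let $3\le j\le4n+1$. By Dirichlet's theorem there are integers $a$ and $k$ with $1\le k\le\ell_1$ such that $t=|k\ell_j-a\ell_1|\le1$. Then
$$t\le\varrho(t)\preceq\|e_t\|+\theta_1\le k\|e_{\ell_j}\|+\theta_1\preceq\theta_j.$$
So $t_j=a\ell_1/k$ satisfies $\varrho(t_j)\preceq\theta_j$. Also $1\le t_j<\ell_{j-1}$, and hence $\varrho(t_j)>\theta_{j-1}$. If $C$ is large, then $\theta_j^2\le\theta_1$, and \eqref{et} yields
$$\theta_{j-1}\preceq\|e_{t_j}\|\preceq\theta_j,\qquad\dist(e_{t_j},\mathcal V)\preceq\theta_1.$$

The Fourier coefficients of $e_{t_j}$ are those of $c$ multiplied by numbers $\zeta-1$ with $\zeta^k=1$. Each such number is zero or has modulus at least $4/k\ge4/\tau$. By Parseval's identity,
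$$|\langle e_{t_j},e_{t'}\rangle|\le\tau\|e_{t_j}\|^2\qquad\text{for every }t'.$$
Consider the $2n$ unit vectors $e_{t_j}/\|e_{t_j}\|$, $j=3,5,\dots,4n+1$. Their mutual inner products, and their distances to $\mathcal V$, are all $\preceq Y^{-1}$. This is impossible for large $C$, since $\dim\mathcal V=2n-1$.
\end{proof}

Now let $u$, $E$ and $\xi_j$ be as in Proposition~\ref{proptubes}. Split $E$ into disjoint sets $E_j\subset\T(\xi_j,3,\La\la^{-1/2})$, and put
$$m_j=\la^{-1}\int_{E_j}|u|^q\,dV_g,\qquad m(J)=\sum_{j\in J}m_j,\qquad G_j=\la^{-1}\1_{E_j}|u|^{q-2}u.$$
By \eqref{sogge}, $m(J)\lesssim1$. We also have
\begin{equation}\label{Gj}
\langle u,G_j\rangle=m_j,\quad\la^{\frac1q}\|G_j\|_{q'}=m_j^{1/q'},\quad|G_j|\le\la^{\frac d4}\La^5,\quad\|G_j\|_2\le\La^4.
\end{equation}
Let $F_j^\pm$ be obtained from $G_j$ as in \eqref{dual}, with $K=\La$ and $R=\La^{20}$, so that $h=\la^{-1/2}\La^{-80}$. Then
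\begin{equation}\label{approx}
\sum_j|m_j-\langle u,F_j^++F_j^-\rangle|\lesssim\La^{-9/2}.
\end{equation}
We shall bound $m(J)$ in terms of the measure
$$d\nu=\bigl(|u|^2+\delta^{-2}|Hu|^2\bigr)dV_g.$$
By \eqref{u}, $\nu(M)\lesssim1$, and Lemma~\ref{lemoverlap} applies to both terms of $\nu$. Finally, let
$$T=\min(\e\log\la,\delta^{-1}),$$
and let $J(\omega,\tau,r)$ be the set of $j$ such that $\xi_j$ or $-\xi_j$ is within distance $r$ of the orbit segment $\{\Phi_t\omega:0\le t\le\tau\}$.

\begin{proposition}\label{proporbit}
There is a constant $C_1=C_1(M,g)$ such that the following holds if $\e$ is small and $\la$ is large. Suppose that
$$1\le\tau\le T,\qquad e^\tau(\log\la)^3\le Z\le\La^4,\qquad\La^{80}\le\la^{\frac12}r\le\la^{\sqrt\e}.$$
If $J\subset J(\omega,\tau,r)$ and $m(J)\ge Z^{-1}$, then
$$m(J)^{\frac2q}\lesssim(\tau^{-1}+\beta)\,\nu\bigl(\T(\omega,10\tau,rZ^{C_1})\bigr).$$
\end{proposition}

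\begin{proof}
Write $m=m(J)$. We shall use Lemma~\ref{lemgap} with $Y=Z^D$, where $D=D(M,g)$ is a large number chosen at the end of the proof. The exponents $C$ below do not depend on $D$. Since $\e$ is chosen after $D$, any fixed power of $Z$ or $Y$ is at most $\la^{\sqrt\e}$. Note also that $\delta^{-1}\le Z$.

\smallskip
\noindent\emph{Step 1: Orientation.}
Changing the signs of some $\xi_j$, which interchanges the roles of $F_j^+$ and $F_j^-$, we may assume that each $\xi_j$, $j\in J$, is within $r$ of the orbit segment. By \eqref{approx}, one of the two sums $\sum_J\langle u,F_j^\pm\rangle$ has modulus at least $m/4$. If it is the one with the minus sign, we replace $\omega$ by $-\Phi_\tau\omega$ and every $\xi_j$ by $-\xi_j$. So we may assume that
\begin{equation}\label{F}
|\langle u,F\rangle|\ge m/4,\qquad F=\sum_{j\in J}F_j^+,
\end{equation}
provided that we prove the estimate with $8\tau$ in place of $10\tau$. Let $\gamma=\gamma_\omega$, and let $\theta$ and $\ell$ be given by Lemma~\ref{lemgap}.

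\smallskip
\noindent\emph{Step 2: The number of turns.}
We choose an integer $N\ge1$ such that $N\ell\le2/\delta$ and, with $I^*=[-5,(N+1)\ell+5]$,
\begin{align}
\dist(\Phi_{s+k\ell}\omega,\Phi_s\omega)&\le Z^C\theta,&&|s|\le8\tau,\ 0\le k<N,\label{stay}\\
\|S(s,s')\|&\le Z^C,&&s,s'\in I^*.\label{Supper}
\end{align}
If $\ell=\tau$ we simply take $N=1$.

Suppose that $\ell<\tau$, so that $\dist(\Phi_\ell\omega,\omega)\le\theta$. Let $\Psi$ be the map $\Phi_\ell$ written in normal coordinates on $SM$ centered at $\omega$, and let $\sM=d\Psi(0)$. Let $e^\varkappa$ be the larger of $1$ and the spectral radius of $\sM$. Then $0\le\varkappa\lesssim\ell$. We take
\begin{equation}\label{N}
N=\Bigl\lceil\min\Bigl(\frac\tau\varkappa,\frac1{\delta\ell}\Bigr)\Bigr\rceil,
\end{equation}
where $\tau/0=\infty$. Since $\ell\le\tau\le\delta^{-1}$, we have $N\ell\le2/\delta$ and $N\varkappa\lesssim\tau$. Putting $\sM$ in triangular form by a unitary matrix, we see that
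$$\|\sM^k\|\lesssim(1+k)^{2n}(1+\|\sM\|)^{2n}e^{\varkappa k}\le Z^C,\qquad0\le k\le N.$$
The points $x_k=\Psi^k(0)$ satisfy $x_{k+1}=\sM x_k+O(\theta+Z^C|x_k|^2)$. As $\theta\le\la^{-1/3}$, summing this recurrence shows by induction that $|x_k|\le Z^C\theta$ for $k\le N$. This gives \eqref{stay}.

It also gives $d\Psi(x_k)=\sM+O(Z^C\theta)$. For $k'+k\le N$ the products $\Pi_k=d\Psi(x_{k'+k-1})\cdots d\Psi(x_{k'})$ satisfy
$$\Pi_k-\sM^k=\sum_{0\le i<k}\sM^{k-1-i}\bigl(d\Psi(x_{k'+i})-\sM\bigr)\Pi_i,$$
so by induction $\Pi_k=\sM^k+O(Z^C\theta)$. Now $\|\Pi_k\|\approx\|S((k'+k)\ell,k'\ell)\|$, and moving the arguments of $S$ by $O(\ell)$ changes its norm by a factor $O(e^{C\ell})$. We obtain \eqref{Supper}. Since the norm of a matrix is at least its spectral radius, and $\|S\|\ge1$, we also obtain
\begin{equation}\label{Slower}
\|S(s,s')\|\gtrsim e^{-C\ell}e^{\varkappa|s-s'|/\ell},\qquad s,s'\in I^*.
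\end{equation}

\smallskip
\noindent\emph{Step 3: The test function.}
For each $j\in J$ there is a $t_j\in[0,\ell]$ with $\dist(\xi_j,\Phi_{t_j}\omega)\le Z^C\theta$. This is clear if $\ell=\tau$. Otherwise we subtract $\ell$ at most $\tau$ times from a time in $[0,\tau]$, at a cost of $O(e^{C\tau}\theta)$ each time. By \eqref{stay}, $\xi_j$ is then within $Z^C\theta$ of $\Phi_{t_j+k\ell}\omega$ for all $0\le k<N$. So we can lift $F_j^+$ to each of the $N$ turns. With $\1_{j,k}$ denoting the indicator function of $\{|s-t_j-k\ell|\le5,\ |z|\le\la^{1/2}\}$, put
$$f^{(k)}=\sum_{j\in J}\1_{j,k}(F_j^+)_\gamma,\qquad
f_*^{(k)}=\sum_{j\in J}\1_{j,k}\bigl|(\mathcal A_h|G_j|)_\gamma\bigr|,$$
and let $f$ and $f_*$ be their sums over $0\le k<N$. These functions are supported in $I\times\{|z|\le K\}$, where $I=[-5,N\ell+5]$ and $K=Z^C\theta\la^{1/2}\ge\La^{80}$. The function $f$ is smooth, and
\begin{equation}\label{pair}
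\iint u_\gamma\bar f\mathcal J\,dsdz=N\langle u,F\rangle.
\end{equation}

Let $s_j$ be the first Fermi coordinate along $\gamma_{\xi_j}$. This function does not depend on the choice of frame, and it depends smoothly on $\xi_j$. So on the support of each lift, the derivatives of $s_j-s$ of positive order are $O(K\la^{-1/2})$. Since $h^{-1}\le K\la^{1/2}$, \eqref{packet} gives
$$|\nabla^a(e^{-i\la s}F_j^+)|\lesssim(K\la^{\frac12})^a\mathcal A_h|G_j|,$$
and this implies \eqref{fbounds}.

The $G_j$ have disjoint supports, so \eqref{Gj} gives $f_*\lesssim\La^5$, and hence $f_*\le K$. Next, group the indices $j$ according to the integer part of $t_j$. The lifts of one group to a given turn lie in a single Fermi chart, and the $s$-supports of the different groups and turns have bounded overlap within $f_*^{(k)}$ and within $f_*$, respectively. Using \eqref{Gj} and the boundedness of $\mathcal A_h$, we get
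\begin{equation}\label{fnorm}
\|f_*^{(k)}\|_{q'}^{q'}\lesssim m,\qquad\|f_*\|_{q'}^{q'}\lesssim Nm.
\end{equation}
Thus Lemma~\ref{lemflux} applies with $X=Z^C$, and we may take $C$ so large that its error term is negligible compared with $m\ge Z^{-1}$. Note that $K'\la^{-1/2}\le Z^C\theta$.

\smallskip
\noindent\emph{Step 4: The size of $V$.}
We claim that
\begin{equation}\label{Vsize}
\sup_s\|V(s)\|_2^2\lesssim N^2\ell\,(\tau^{-1}+\beta)\,m^{\frac2{q'}}.
\end{equation}
By \eqref{str} and \eqref{fnorm}, the left side is $O((Nm)^{2/q'})$. This proves the claim if $\ell=\tau$. In the setting of Theorem~\ref{thm1} it also proves the claim if $N\ge1/(\delta\ell)$, because then $N^{2/q'}=N^2N^{-2/q}\le N^2\ell\delta^{2/q}$.

In the other cases write $V(s)=\sum v_k$, where $v_k$ is the contribution of $f^{(k)}$. By \eqref{str}, $\|v_k\|_2^2\lesssim m^{2/q'}$. If $|k-k'|\ge22$, the $s$-supports of $f^{(k)}$ and $f^{(k')}$ have length $O(\ell)$ and are at least $|k-k'|\ell/2$ apart. So by \eqref{disp} and H\"older's inequality
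\begin{equation}\label{cross}
|\langle v_k,v_{k'}\rangle|\lesssim\ell^{\frac2q}m^{\frac2{q'}}\sup\|S(s,s')\|^{-\frac1{d+2}},
\end{equation}
the supremum being taken over these supports.

In the remaining case of Theorem~\ref{thm1} we have $\varkappa>0$ and $N\ge\tau/\varkappa$. By \eqref{cross} and \eqref{Slower},
$$\|V(s)\|_2^2\lesssim m^{\frac2{q'}}\sum_{k,k'}\min\bigl(1,e^{C\ell-c\varkappa|k-k'|}\bigr)
\lesssim\frac{N\ell}\varkappa\,m^{\frac2{q'}}\le\frac{N^2\ell}\tau\,m^{\frac2{q'}}.$$
In the setting of Theorem~\ref{thm2}, \eqref{cross} and \eqref{growth} give $\|V(s)\|_2^2\lesssim Nm^{2/q'}$. This suffices, since $N\ell\gtrsim\tau$ by \eqref{N}. The claim is proved.

\smallskip
\noindent\emph{Step 5: The mass in one turn.}
By \eqref{stay}, the part of the cylinder where $s\in I^*$ and $|z|\le K'$ is mapped into $\T=\T(\omega,8\tau,Z^C\theta)$. We claim that for every interval $I'\subset I^*$ of length at most $\ell$,
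\begin{equation}\label{turn}
\int_{I'}\int_{|z|\le K'}\bigl(|u_\gamma|^2+\delta^{-2}|(Hu)_\gamma|^2\bigr)dzds\lesssim\nu(\T)+Z^CY^{-1}.
\end{equation}
It is enough to prove this when $|I'|\le\ell/3$. Let $s,s'\in I'$ with $|s-s'|\ge1$. Shift both times into $[-8\tau,8\tau]$ by the same multiple of $\ell$. If $D$ is large, \eqref{stay} and \eqref{gap} then give
$$\dist(\Phi_s\omega,\Phi_{s'}\omega)\ge Z^{-C}Y\theta.$$
We also have $\dist(\Phi_s\omega,-\Phi_{s'}\omega)\gtrsim e^{-C\tau}\ge Y\theta$. Indeed, $\Phi_{(s'-s)/2}$ takes these two vectors to a pair of opposite unit vectors.

Cut $I'$ into consecutive unit intervals, the last of which may be shorter, and treat the even and the odd ones separately. By Lemma~\ref{lemoverlap}, the tubes of radius $K'\la^{-1/2}$ over two different intervals of the same parity meet in a set of $\nu$-measure $O(Z^C/Y)$. The sum of the $\nu$-measures of the tubes is at most the measure of their union plus the sum over pairs of the measures of the intersections. There are $O(\tau^2)$ pairs, so \eqref{turn} follows.

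\smallskip
To finish, cover $I^*$ by $O(N)$ intervals of length $\ell$. Lemma~\ref{lemflux}, \eqref{F}, \eqref{pair} and \eqref{turn} give
$$Nm\lesssim\sup_s\|V(s)\|_2\,\bigl(\ell^{-\frac12}+N\delta\ell^{\frac12}\bigr)\bigl(\nu(\T)+Z^CY^{-1}\bigr)^{\frac12}.$$
Since $N\delta\ell\le2$, it follows from \eqref{Vsize} that
$$m^{\frac2q}\lesssim(\tau^{-1}+\beta)\bigl(\nu(\T)+Z^{C-D}\bigr).$$
As $m\ge Z^{-1}$, the last term can be absorbed into the left side if $D$ is large. Finally $\theta\le rZ^{4nD}$, so we may take $C_1=C+4nD$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{secproof}

We first add up the contributions of the different orbits. They are removed in decreasing order of weight. Lighter orbits are followed for shorter times and at finer scales, so that the total change of scale stays under control.

\begin{proof}[Proof of Proposition~\ref{proptubes}]
We must show that $\sum m_j\lesssim\beta^{q/2}$. Fix $b$ with $1<b<\min(2,q/2)$, and let $k_*$ be the least $k$ with $2^{b^k}\ge\La$. Then $2^{b^{k_*}}\le\La^2$ and $k_*\lesssim\log\log\la$. For $0\le k\le k_*$ set
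$$\tau_k=\max(1,2^{-k}T),\qquad w_k=\beta^{\frac q2}2^{-b^k},\qquad Z_k=e^{\tau_k}(\log\la)^32^{b^k}.$$
By \eqref{beta},
$$w_k\ge Z_k^{-1},\qquad Z_k\le\La^4,\qquad\tau_k^{-1}+\beta\lesssim2^k\beta.$$
Define scales by $r_{k_*}=\La^{80}\la^{-1/2}$ and $r_{k-1}=r_kZ_k^{C_2}$, where $C_2=C_2(M,g)$ will be fixed below. Summing two geometric series, we find that $\prod Z_k\le\La^C$ for large $\la$. So $r_0\le\la^{-1/2+\sqrt\e}$ if $\e$ is small, and Proposition~\ref{proporbit} can be used with $(\tau_k,Z_k,r_k)$ for every $k$. Write $J_k(\omega)=J(\omega,\tau_k,r_k)$.

Let $\Sigma_0$ be the set of all indices. For $k\ge1$, call $\omega$ \emph{$k$-heavy} if $m(J_k(\omega)\cap\Sigma_{k-1})\ge w_k$. Let $\Sigma_k$ be what remains of $\Sigma_{k-1}$ after removing $J_k(\omega)$ for every $k$-heavy $\omega$. Then
\begin{equation}\label{light}
m(J_k(\omega)\cap\Sigma_k)\lesssim w_k\qquad\text{for all }\omega\in SM,\ 0\le k\le k_*.
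\end{equation}
For $k\ge1$ this holds by construction, and for $k=0$ it follows from Proposition~\ref{proporbit} and $\nu(M)\lesssim1$.

Fix $k\ge1$, and put $r'=r_kZ_k^{C_1}$ and $\vartheta=r'Z_k^6$. Choose a maximal family of $k$-heavy vectors $\omega_1,\dots,\omega_{N_k}$ such that
$$\dist(\Phi_t\omega_i,\pm\Phi_{t'}\omega_{i'})\ge\vartheta\qquad\text{for }i\ne i',\ \ |t|,|t'|\le10\tau_k,$$
with both signs. By Lemma~\ref{lemoverlap}, any two of the tubes $\T(\omega_i,10\tau_k,r')$ meet in a set of $\nu$-measure $O(\tau_k^2Z_k^{-6})=O(Z_k^{-4})$. Hence the $\nu$-measures of any $N'\le Z_k^2$ of them have sum $O(1)$. For such $N'$, Proposition~\ref{proporbit} gives $N'w_k^{2/q}\lesssim2^k\beta$, that is, $N'\lesssim2^k2^{2b^k/q}$. This bound is much smaller than $Z_k^2$, so in fact
\begin{equation}\label{count}
N_k\lesssim2^k\,2^{2b^k/q}.
\end{equation}

If $\omega$ is $k$-heavy, then by maximality there are $i$ and $|t|,|t'|\le10\tau_k$ such that $\Phi_t\omega$ is within $\vartheta$ of $\pm\Phi_{t'}\omega_i$. Each $\Phi_s\omega$, $0\le s\le\tau_k$, is then within $Ce^{C\tau_k}\vartheta$ of some $\pm\Phi_{s'}\omega_i$ with $|s'|\le21\tau_k$. If $C_2$ is large enough, it follows that
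$$J_k(\omega)\subset\bigcup_{a\in\Z,\ |a|\le21}J_{k-1}(\Phi_{a\tau_k}\omega_i).$$
By \eqref{light} for $k-1$ and \eqref{count},
$$m(\Sigma_{k-1}\setminus\Sigma_k)\lesssim N_kw_{k-1}\lesssim\beta^{\frac q2}\,2^k\,2^{-(1-2b/q)b^{k-1}}.$$
Since $1<b<q/2$, the sum over $k$ is $O(\beta^{q/2})$.

Finally, $j\in J_{k_*}(\xi_j)$ for each $j$. So if $j\in\Sigma_{k_*}$, then $m_j\lesssim w_{k_*}\le\beta^{q/2}\La^{-1}$ by \eqref{light}. There are at most $\La$ indices, and the proof is complete.
\end{proof}

It remains to treat the large values of $u$. For this we need B\'erard's kernel estimate. Let $\Theta=|\rho|^2$, and let $a\in C_0^\infty((-1,1))$ equal one on $[-\frac12,\frac12]$. There is a constant $C_0\ge1$ such that for $1\le T_1\le\log\la$ the kernel of
$$\mathcal G_\la=\frac1{2\pi T_1}\int(1-a(t))\,\hat\Theta(t/T_1)\,e^{it(\la-P)}\,dt$$
satisfies
\begin{equation}\label{global}
|\mathcal G_\la(x,x')|\lesssim\la^{\frac d2}e^{C_0T_1}.
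\end{equation}
In this form the estimate is \cite[(2.19)]{HS}, where the curvature is nonpositive. It is obtained by replacing $e^{-itP}$ with $2\cos tP$ and lifting to the universal cover. There $O(e^{CT_1})$ deck transformations contribute, and the Hadamard parametrix bounds each contribution by $O(\la^{d/2}e^{CT_1})$. All that is required of the geometry is that this parametrix exist globally, with exponential bounds for its coefficients and remainder. On manifolds without conjugate points this is provided by \cite{Berard} and \cite{Bon}; a detailed account is in \cite{Keeler}.

\begin{proof}[Proof of Theorems~\ref{thm1} and \ref{thm2}]
Let $u$ satisfy \eqref{u}, and fix $\e$ so small that Propositions~\ref{proptubes} and \ref{propreduce} both apply. With the notation of the latter, take $E=A_-\cap E_0$ in the former. By \eqref{beta},
$$\int_{A_-}|u|^q\,dV_g\lesssim\la\beta^{\frac q2}+\la^{1-c}\lesssim\la\beta^{\frac q2}.$$

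On $A_+=M\setminus A_-$ we argue as in \cite{BHS} and \cite{HS}. Let $T_1=\min\bigl((3C_0)^{-1}\log\alpha,\ \delta^{-1}\bigr)$, so that $T_1^{-1}\lesssim\beta$. We can write $u=\rho(T_1(\la-P))f$ with $\|f\|_2\le2$. Put $\mathcal N=\|u\|_{L^q(A_+)}$ and $G=\1_{A_+}|u|^{q-2}u$. Then
$$\langle u,G\rangle=\mathcal N^q,\qquad\|G\|_{q'}=\mathcal N^{q-1},\qquad\|G\|_1\le\la^{-\frac d4}\alpha^{-\frac13}\mathcal N^q.$$
The operator $\Theta(T_1(\la-P))-\mathcal G_\la$ is a function of $P$ whose value at $t$ is $O(T_1^{-1}(1+|\la-t|)^{-k})$ for every $k$. By \eqref{sogge}, summed over unit bands, its norm from $L^{q'}$ to $L^q$ is $O(T_1^{-1}\la^{2/q})$. Together with \eqref{global}, this gives
$$\mathcal N^{2q}\le4\langle\Theta(T_1(\la-P))G,G\rangle
\lesssim T_1^{-1}\la^{\frac2q}\mathcal N^{2q-2}+\alpha^{-\frac13}\mathcal N^{2q}.$$
For large $\la$ the last term can be absorbed, and we get $\mathcal N^q\lesssim\la\beta^{q/2}$.

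Thus $\|u\|_q\lesssim\la^{1/q}\beta^{1/2}$ for large $\la$, which is the assertion of each theorem. For bounded $\la$ there is nothing to prove.
\end{proof}

\section{Concluding remarks}\label{secfinal}

We first check that \eqref{growth} holds if the sectional curvatures are nonpositive and $\operatorname{Ric}\le-c^2<0$. In this case $\dot\sA\sA^{-1}\ge0$ for $s>s'$. By the Riccati equation its trace $\phi$ satisfies $\dot\phi\ge c^2-\phi^2$, and $\phi\to+\infty$ as $s\downarrow s'$. So $\phi\ge c$, and $\det\sA$ grows exponentially, uniformly over all geodesics.

We do not know whether \eqref{main} is optimal for the eigenfunctions of any manifold without conjugate points, and it seems likely that a power of $\la$ can be saved. We have not been able to go beyond the factor $(\log\la)^{-1/2}$. As we noted in the introduction, even an $o(1)$ improvement of \eqref{main} would improve B\'erard's bound \eqref{berard}. Along a uniformly unstable geodesic our argument stops at time $c\log\la$, so it gives no information in that direction.

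For $2<p<p_c$, the gain in \eqref{sub} is smaller than the $(\log\la)^{-1/2}$ which is known for Anosov flows \cite{Zhang}. Whether the full gain holds for these exponents on all manifolds without conjugate points is open. Heuristically, the difficulty is a geodesic which spends time $\log\la$ in a flat region, without returning close to itself, and then enters a region of negative curvature. A Knapp example along the flat stretch, of width $(\la^{-1}\log\la)^{1/2}$, has the size allowed by \eqref{sub}. To rule it out one would apparently have to follow it past the Ehrenfest time of the unstable part.

Finally, the absence of conjugate points was used only in Lemma~\ref{lemstr} and in \eqref{global}. The reduction in \S\ref{seclocal}, Lemma~\ref{lemgap} and the covering argument are valid on any compact manifold. It would be interesting to combine them with weaker dispersive bounds, such as those for product manifolds in \cite{Zhang}.

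\end{document}
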